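\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{convention}{Convention}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\St}{St}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}(2)}
\newcommand{\cA}{\mathcal A}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}

\begin{document}

\title[Area-preserving minimizers]{Partial regularity theorem for area-preserving minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that planar maps minimizing a strongly quasiconvex energy under the constraint $\det Du=1$ are regular outside a closed null set. This removes the Lipschitz and nondegeneracy assumptions from a theorem of Evans and Gariepy.
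\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a bounded domain $\Omega\subset\R^2$, consider the energy $\int_\Omega W(Du)\,dx$ of maps $u\colon\Omega\to\R^2$. A classical theorem of Evans \cite{E}, see also \cite{AF}, states that \emph{if $W$ is strongly quasiconvex and has polynomial growth, then every minimizer is of class $C^{1,\alpha}$ in an open set of full measure}. The proof compares $u$ with maps $\zeta u+(1-\zeta)\ell$, where $\ell$ is affine and $\zeta$ is a cut-off function.

Deformations of an incompressible body satisfy the constraint $\det Du=1$. Ball \cite{B1} proved that polyconvex energies have minimizers under this constraint. However, the comparison maps above violate it, and one is left with the following question, a case of the regularity problem of nonlinear elasticity \cite{B2}.

\begin{quote}
\emph{Is an energy-minimizing area-preserving map regular outside a closed set of measure zero?}
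\end{quote}

Evans and Gariepy \cite{EG2} proved partial regularity for minimizers which are assumed to be Lipschitz and to satisfy a nondegeneracy condition. The latter permits a change of variables that removes the constraint. The existence theory provides neither assumption. Chaudhuri and Karakhanyan \cite{CK,K} constructed the pressure and obtained regularity under other additional hypotheses on the minimizer or on its pressure. As far as we know, it has been open even for $W(F)=|F|^2$ whether a minimizer must be of class $C^1$ near some point.

In this article we answer the question affirmatively. For the statement, let $2\le p<\infty$ and set
\[
\cA^p(\Omega)=\{u\in W^{1,p}(\Omega,\R^2)\colon \det Du=1\text{ a.e.}\},\qquad \Lambda(F)=|F|^2+|F|^p .
\]
A map $u\in\cA^p(\Omega)$ is a \emph{local minimizer} if $\int_BW(Du)\le\int_BW(Dv)$ whenever $B\Subset\Omega$ is a disk, $v\in\cA^p(B)$, and $v-u$ has compact support in $B$. We call $W$ \emph{strongly quasiconvex on $\SL$} if, for some $\gamma>0$,
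\begin{equation}\label{qc}
\int_{B_1}\big(W(Dv)-W(A)\big)\,dx\ge\gamma\int_{B_1}\Lambda(Dv-A)\,dx
\end{equation}
for all $A\in\SL$ and all $v\in\cA^p(B_1)$ such that $v-Ax$ has compact support in the unit disk $B_1$. Since only area-preserving maps are tested, this is weaker than the usual strong quasiconvexity.

\begin{thm}\label{main}
Let $2\le p<\infty$. Suppose that $W\in C^2(\R^{2\times2})$ is strongly quasiconvex on $\SL$ and that $|DW(F)|\le L(1+|F|^{p-1})$. Then for every local minimizer $u\in\cA^p(\Omega)$ there is an open set $\Omega_0\subset\Omega$ of full measure such that $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for all $\alpha<1$.

If $W$ is smooth, then $u$ is smooth in $\Omega_0$, and locally in $\Omega_0$ there is a smooth pressure $P$ for which
\begin{equation}\label{EL}
\dv\big(DW(Du)-P\cof Du\big)=0 .
\end{equation}
\end{thm}

The theorem covers the incompressible neo-Hookean energy $W(F)=|F|^2$. It also holds for minimizers among injective maps, because our comparison maps are injective whenever $u$ is. In general one cannot take $\Omega_0=\Omega$. Indeed, the well-known double covering $re^{i\theta}\mapsto 2^{-1/2}re^{2i\theta}$ belongs to $\cA^p(B_1)$. Every map in $\cA^p(B_1)$ with the same boundary values is a proper map of degree two onto a disk, and hence has a branch point.

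Theorem \ref{main} rests on the following substitute for the cut-off function. Here $B_t=B(0,t)$.

\begin{thm}\label{cut}
For $2\le p<\infty$ there are constants $\eta>0$ and $C$ with the following property. Let $\frac12\le s<t\le1$, $d=t-s$ and $R=B_t\setminus\overline{B_s}$. Suppose that $u\in\cA^p(B_t)$ satisfies $|u-\id|\le\eta d^2$. Then there is $v\in\cA^p(B_t)$ such that $v=u$ outside a compact subset of $R$, $v=\id$ near the middle circle of $R$, and
\begin{equation}\label{cutest}
\int_R|Dv-I|^q\,dx\le C\int_R\big(|Du-I|+d^{-4}|u-\id|\big)^q\,dx
\end{equation}
for $q=2$ and $q=p$. If $u$ is injective, then $v$ is injective and has the same image.
\end{thm}

\subsection*{Comparison to earlier constructions}
Cut-off constructions that preserve injectivity were given by Bene\v sov\'a and Kru\v z\'\i k \cite{BKr} for planar bilipschitz maps, and by Bene\v sov\'a and Kampschulte \cite{BKa} for quasiconformal maps. They do not preserve the value of the Jacobian. Neither do the approximation schemes for Sobolev homeomorphisms surveyed in \cite{H}. Correcting the Jacobian afterwards by the theorem of Dacorogna and Moser \cite{DM} requires it to be positive and H\"older continuous. In Theorem \ref{cut} the gradient is only $p$-integrable, the constraint is kept exactly, and the estimate is linear in the energy.

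\subsection*{Idea of the proof}
The key idea comes from the reflection theorem of Koskela, Pankka and Zhang \cite{KPZ}. They use a homeomorphism with no good analytic properties only to transport a Whitney partition. The transported sets are refined into balanced pieces, of which there may be arbitrarily many. Each Whitney square is then cut into long thin strips, one for each piece. Every strip crosses the whole square, and its width is chosen so that the Jacobian gets the required size.

We use $u$ in the same way. The preimage of a Whitney cell of size $\delta$ is cut into triangles, each at the scale $r$ on which $u$ oscillates by about $\delta$. Such a triangle is mapped onto a strip of length about $\delta$ and width about $r^2/\delta$. This preserves area, and the gradient $\delta/r$ is controlled by the maximal function of $Du$.

Two difficulties are absent from \cite{KPZ}. Our triangles do not lie in a row, so we arrange them in a tree and bend the strips into nested arches. The picture resembles the rectilinear cartograms of graph drawing \cite{BMS,A}. Moreover, the Jacobian has to be exact, and for this we use a discrete form of Moser's method.

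\subsection*{Application: Existence of minimizers}
Say that $W$ is \emph{quasiconvex on $\SL$} if \eqref{qc} holds with $\gamma=0$. This is the $W^{1,p}$-quasiconvexity of Ball and Murat \cite{BM}, with $W=\infty$ off $\SL$, and it is necessary for weak lower semicontinuity. The lower semicontinuity results in \cite{B1,CD} rely on polyconvexity. Theorem \ref{cut} shows that the necessary condition suffices.

\begin{cor}\label{lsc}
Let $2\le p<\infty$, and let $W\colon\SL\to[0,\infty)$ be continuous and quasiconvex on $\SL$, with $W(F)\le L(1+|F|^p)$. Then $\int_\Omega W(Du)$ is sequentially weakly lower semicontinuous on $\cA^p(\Omega)$. If also $W(F)\ge|F|^p/L-L$, then the energy attains its minimum on $\cA^p(\Omega)\cap(u_0+W^{1,p}_0)$ for each $u_0\in\cA^p(\Omega)$.
\end{cor}

Our construction is two-dimensional. It gives no bound for the dimension of the singular set, and it does not decide whether injective minimizers can be singular.

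\section*{Notation and terminology}

We write $|\cdot|$ for the area of a set and for the length of a segment or a polygonal curve. The disk concentric with $D$ and $\lambda$ times as large is $\lambda D$. A map is \emph{PL} if it is affine on the triangles of a locally finite triangulation.

A Euclidean triangle is \emph{$K$-fat} if its angles are at least $1/K$. We also use abstract surfaces obtained by gluing such triangles isometrically along their sides. Derivatives on them are computed triangle by triangle. A \emph{$K$-fat polygon} is a closed disk glued from at most $K$ such triangles. Two triangles are \emph{adjacent} if they share a side, and a \emph{chain} is a sequence of successively adjacent triangles. A \emph{flux} is a function $\phi(S,S')=-\phi(S',S)$ on pairs of adjacent triangles, and $\dv\phi(S)=\sum_{S'}\phi(S,S')$.

\section{Preliminaries}

\subsection{Area-preserving maps}
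A map $u\in\cA^2(\Omega)$ is continuous and takes null sets to null sets \cite{VG}. Its distortion $|Du|^2$ is integrable. By the theorem of Iwaniec and \v Sver\'ak \cite{IS}, it is therefore a homeomorphism followed by a holomorphic function. In particular $u$ is open, and a point of degree one has exactly one preimage. By the area formula, $u$ preserves area wherever it is injective.

By openness, the image of a closed disk lies in the convex hull of the image of its boundary. Integration over circles gives, for $r<r'$ and disks contained in $\Omega$,
\begin{equation}\label{osc}
\begin{gathered}
\diam u(B(x,r))\le Cr\fint_{B(x,2r)}|Du|,\\
\big(\diam u(B(x,r))\big)^2\log\frac{r'}r\le C\int_{B(x,r')}|Du|^2 .
\end{gathered}
\end{equation}
Hence \emph{a bounded sequence in $\cA^2(\Omega)$ that converges in $L^2$ converges locally uniformly}.

\subsection{Whitney squares}
Let $\varrho\ge0$ be a $1$-Lipschitz function on $\R^2$ with bounded support. The \emph{Whitney squares of $\varrho$} are the maximal closed dyadic squares whose side length $l$ satisfies $10l\le\varrho$ throughout the square. They form a locally finite tiling of $\{\varrho>0\}$. By maximality, $10l\le\varrho<23l$ on each of them. Thus the side lengths of touching squares differ by a factor of at most two.

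\subsection{Moving mass}

\begin{lem}\label{transfer}
Consider a surface with a locally finite simplicial triangulation by $K$-fat triangles. Let $\rho,\rho'$ be densities with values in $[1/K,K]$, constant on each triangle. Suppose that there is a flux with $|\phi(S,S')|\le K|S|$ and $\dv\phi(S)=\int_S(\rho-\rho')$. Then some PL homeomorphism $\theta$ pushes $\rho$ forward to $\rho'$ and has the following properties, with $C=C(K)$.
\begin{enumerate}
\item We have $|D\theta|\le C$, and $y$ and $\theta(y)$ are joined by a chain of at most $C$ triangles.
\item The map $\theta$ is the identity on the boundary, and on each $S$ with $\phi(S,\cdot)=0$.
\item If the surface lies in the plane and $\rho'=1$, then
\[
|D\theta(y)-I|\le C\max|\phi(S,S')|/|S|,
\]
where $S$ ranges over the triangles joined to $y$ by a chain of at most $C$ triangles.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first adjacent triangles $S_i=abc_i$, $i=1,2$, and two pairs of densities $(\rho_1,\rho_2)$ and $(\rho_1',\rho_2')$ in $[1/(2K),2K]$ with the same total mass. Let $\lambda$ and $\lambda'$ be the respective fractions of the mass lying in $S_1$. Let $\chi_\lambda$ be affine on each $S_i$ and send $a,b,c_1,c_2$ to $(0,1)$, $(0,-1)$, $(-\lambda,0)$, $(1-\lambda,0)$. It takes the first pair of densities to a constant. Follow $\chi_\lambda$ by the area-preserving map
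\[
(x_1,x_2)\mapsto\big(x_1+(\lambda-\lambda')(1-|x_2|),\,x_2\big)
\]
and then by $\chi_{\lambda'}^{-1}$. This \emph{move} takes the first pair of densities to the second, fixes the boundary of $S_1\cup S_2$, and has derivative bounded by $C$.

In the plane we want in addition that the derivative of the move differs from $I$ by at most $C\kappa$, where $\kappa$ is the largest deviation of the four densities from $1$. This is automatic unless $\kappa$ is small in terms of $K$. For small $\kappa$ we use a different move, based on the incenter split of Powell and Sabin \cite{PS}. Let $\bar\rho$ be the mean density and $o_i$ the incenter of $S_i$. Send $o_i$ to
\[
\tilde o_i=c_i+(\rho_i/\bar\rho)(o_i-c_i),
\]
fix $\partial S_i$, and extend affinely to the three triangles at $o_i$. The density becomes $\bar\rho$ on $ac_i\tilde o_i$ and $bc_i\tilde o_i$, and a constant on $ab\tilde o_i$. The quadrilateral $a\tilde o_1b\tilde o_2$ is convex, with angles bounded away from $0$ and $\pi$. Sliding the intersection point of its diagonals along $\tilde o_1\tilde o_2$ makes the density equal to $\bar\rho$ there as well. All displacements are at most $C\kappa\diam S_1$. We finish with the inverse of the corresponding map for $(\rho_1',\rho_2')$.

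Now divide the adjacent pairs with nonzero flux into five classes, so that no triangle occurs twice in a class. Treating one class at a time, move the mass $\phi(S,S')/n$ from $S$ to $S'$. Repeat this $n$ times, where $n=\lceil6K^2\rceil$. After each round the density is a convex combination of $\rho$ and $\rho'$, and during a round it changes by at most $1/(2K)$. So all moves are permitted, and (1) and (2) follow. At every stage the density on $S$ differs from $\rho'$ by at most $\sum_{S'}|\phi(S,S')|/|S|$. This gives (3) by the chain rule.
\end{proof}

\begin{lem}\label{fat}
Let $Z,Z'$ be $K$-fat polygons. Let $\varphi\colon\partial Z\to\partial Z'$ be a homeomorphism that maps each boundary edge affinely onto a boundary edge. Then $\varphi$ extends to a PL homeomorphism that multiplies area by a constant and has derivative at most $C(K)\diam Z'/\diam Z$.
\end{lem}

\begin{proof}
Scale both polygons to unit area. There are finitely many combinatorial types of triples $(Z,Z',\varphi)$. For each type fix a PL extension of $\varphi$, simplicial with respect to fixed subdivisions. Transported to the given polygons, it has bounded derivative, and its Jacobian is comparable to $1$ and constant on each of boundedly many fat triangles. Correct the Jacobian by Lemma \ref{transfer}, using a flux along a spanning tree of the adjacency graph.
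\end{proof}

Before applying this lemma we may add boundary vertices. The polygon stays fat as long as the resulting boundary edges have lengths comparable to its diameter.

\section{Construction of the cut-off: the idea}

The proof of Theorem \ref{cut} has four steps, followed by a correction of the Jacobian.

\emph{Step 1:} We partition a smaller annulus $V$ into Whitney cells. We compose $u$ with a map close to the identity, so that the result $h$ nearly fixes all cells apart from a family of controlled total area.

\emph{Step 2:} We triangulate $h^{-1}(V)$ so that the images of the triangles are balanced against the cells. We then replace the preimage of each cell by a union of triangles.

\emph{Step 3:} We reshape these polygons so that the triangles in them form trees.

\emph{Step 4:} We map each polygon onto its cell with constant Jacobian.

Section \ref{sec:cut} makes all these constants equal to one.

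\begin{convention}
Until the end of Section \ref{sec:cut}, we let $u,s,t,d,R$ be as in Theorem \ref{cut} and $q\in\{2,p\}$. We put
\[
m=(s+t)/2,\qquad w=u-\id,\qquad G=|Dw|+d^{-4}|w|,
\]
and we let $M$ be the uncentered maximal function of $|Dw|\mathbf 1_R$. Let
\[
N(a)=\{y\colon||y|-m|\le ad\}.
\]
We fix first a small absolute constant $\epsilon>0$ and then a much smaller one, $\eta$. Constants $C_0$ depend on neither of them. Constants implicit in $\ls$ and $\sim$, or in the words ``bounded'' and ``fat'', depend only on $\epsilon$, $\eta$ and $p$.
\end{convention}

\section{Step 1: Partition $\sQ$ and the map $h$}

Let $V$ be the interior of $N(1/4)$ and put
\[
\delta(y)=\tfrac1{100}\dist(y,\R^2\setminus V),\qquad D_y=B(y,\delta(y)).
\]
Take the Whitney squares of $\delta$. Around each point where four of them meet, cut out a diamond. Its vertices lie on the four edges at distance $l/4$ from the point, where $l$ is the smallest of the four side lengths. The diamonds and the remaining parts of the squares are the \emph{cells} of $\sQ$.

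The cells are convex and have finitely many shapes, and $\diam Q\le\delta(y)/7$ for $y\in Q$. Exactly three edges meet at each vertex, at angles of at least $\pi/2$. Lengths of edges and distances between disjoint edges are at least $\delta/C_0$. Joining the barycenter of each cell to the vertices on its boundary gives a fat triangulation $\sS$ of $V$.

\subsection{Regular cells}
The next definition is a form of the Lipschitz truncation used in \cite{AF}. Let $\varrho_0=10^{-4}d$. A vertex $z$ of $\sS$ is \emph{good} if
\[
\fint_{B(z,\varrho)}|Dw|\le\eta\qquad\text{whenever }\delta(z)\le\varrho\le\varrho_0 .
\]
Set $\bar w(z)=\fint_{D_z}w$ if $\delta(z)\le\varrho_0$, and $\bar w(z)=0$ otherwise. A cell is \emph{regular} if all vertices of $\sS$ in it are good. On any other cell $M>\eta$. Hence the maximal theorem gives
\begin{equation}\label{badarea}
\sum_{Q\text{ not regular}}|Q|\ls\int_R|Dw|^q .
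\end{equation}

\begin{lem}\label{psi}
There is a $C_0\eta$-Lipschitz map $\psi\colon\R^2\to\R^2$ which is affine on the triangles of $\sS$, equals $\bar w$ at the good vertices, and satisfies $|\psi|\le\eta d^2$. For each good vertex $z$,
\[
|w-\psi|\le C_0\eta^{1/3}\delta(z)\qquad\text{on }2D_z .
\]
\end{lem}

\begin{proof}
For distinct good vertices $z,z'$ put $\varrho=|z-z'|+\delta(z)+\delta(z')$, so that $\varrho\le C_0|z-z'|$. If $2\varrho\le\varrho_0$, apply the Poincar\'e inequality on doubling disks about $z$ and $z'$. It shows that $\bar w(z)$ and $\bar w(z')$ both lie within $C_0\eta\varrho$ of the mean of $w$ over $B(z,2\varrho)$. If $2\varrho>\varrho_0$, use $|w|\le\eta d^2$. Thus $\bar w$ is $C_0\eta$-Lipschitz on the good vertices. Take a Lipschitz extension to the plane that is bounded by $\eta d^2$, and replace it on $V$ by its affine interpolation on $\sS$. This is $\psi$.

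It remains to estimate $w-\bar w(z)$ on $2D_z$. Write $\delta=\delta(z)$. If $10\delta>\varrho_0$, the bound for $|w|$ suffices. Otherwise the mean of $|Dw|+|w-\bar w(z)|/\delta$ over $10D_z$ is at most $C_0\eta$. Let $x\in2D_z$ and $\kappa=\eta^{1/3}$. By Fubini's theorem there is a circle about $x$, of radius between $\kappa\delta$ and $2\kappa\delta$, on which
\[
|w-\bar w(z)|\le C_0\eta\kappa^{-2}\delta=C_0\kappa\delta .
\]
Since $u(x)$ lies in the convex hull of the image of this circle, we get $|w(x)-\bar w(z)|\le C_0\kappa\delta$.
\end{proof}

For small $\eta$, the map $\Psi=\id+\psi$ is a bilipschitz homeomorphism of the plane with constant close to $1$. Define
\[
h=\Psi^{-1}\circ u,\qquad X=h^{-1}(V).
\]
Then $|h-\id|\le2|w-\psi|\le4\eta d^2$, and so $X\Subset R$. By degree, $h\colon X\to V$ is a sense-preserving homeomorphism. It changes areas by a factor of at most two. By Lemma \ref{psi} and the choice of $\eta$,
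\begin{equation}\label{calm}
|h-\id|\le\epsilon\delta(y)/10\quad\text{on }D_y\text{, whenever $y$ lies in a regular cell.}
\end{equation}
Every cell contained in $N(1/5)$ is regular and has $\psi=0$ on it, since $\delta>\varrho_0$ there.

\subsection{Local energies}
For $S\in\sS$ fix a vertex $z$ of $S$ and put
\[
D_S=D_z,\qquad \omega_S=\Big(\fint_{2D_S}G^2\Big)^{1/2}.
\]
Let $\beta_S=\min\{1,\omega_S\}$ if $S$ lies in a regular cell, and $\beta_S=1$ otherwise. The disks $2D_S$ have bounded overlap, so \eqref{badarea} gives
\begin{equation}\label{beta}
\sum_{S\in\sS}\beta_S^q|S|\ls\int_RG^q .
\end{equation}
Let $\psi_S$ be the affine map that agrees with $\psi$ on $S$. If $S$ lies in a regular cell, then
\begin{equation}\label{poinc}
|D\psi_S|\ls\beta_S,\qquad\fint_{D_S}|w-\psi_S|\ls\omega_S\diam S .
\end{equation}
When $\delta\le\varrho_0$ at all vertices of $S$, this follows from the Poincar\'e inequality. Otherwise $\diam S\sim d$, and it follows from the term $d^{-4}|w|$ in $G$.

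\section{Step 2: Balanced triangulation $\sT$}

Call an open disk $B\subset X$ \emph{admissible} if $\diam h(B)\le\epsilon\inf_B\delta\circ h$. For $x\in X$ let $r(x)>0$ be the radius of the largest admissible disk about $x$, and put $r=0$ outside $X$. Subdisks of admissible disks are admissible, so $r$ is $1$-Lipschitz. Take the Whitney squares of $r$, and join the center of each to all corners of squares on its boundary. This gives a triangulation $\sT$ of $X$ with finitely many shapes. For $x\in T\in\sT$ we have
\[
\diam T\sim r(x),\qquad\diam h(T)\le\epsilon\,\delta(h(x)).
\]

\subsection{Main features of $\sT$}

\begin{lem}\label{scale}
We have $\delta(h(x))/r(x)\ls1+M(x)$ for $x\in X$. If $y$ lies in a regular cell, then $h^{-1}(\frac12D_y)\subset\frac34D_y$, and
\[
\epsilon\delta(y)/10\le r\le\epsilon\delta(y)\qquad\text{on }\tfrac34D_y .
\]
\end{lem}

\begin{proof}
On $B=B(x,r(x))$ we have $\delta\circ h\ge\delta(h(x))/2$, so $\overline B\subset X$. By maximality, equality holds in the condition defining admissibility. Also $2r(x)\le\diam h(B)+8\eta d^2$, and hence $2B\subset R$. Now \eqref{osc} gives
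\[
\delta(h(x))\ls\diam u(B)\ls r(x)\fint_{2B}|Du|\ls r(x)(1+M(x)).
\]
The inclusion follows from \eqref{calm} and degree. Finally, \eqref{calm} shows that a disk about a point of $\frac34D_y$ is admissible if its radius is $\epsilon\delta(y)/10$, and is not if its radius is $\epsilon\delta(y)$.
\end{proof}

The edges of $\sQ$ are horizontal, vertical or diagonal. Their end points lie in a dyadic lattice of spacing at least $\delta/C_0$. It follows from the lemma that \emph{every edge of $\sQ$ meeting a regular cell is an edge path of $\sT$}.

\subsection{Polygonal preimages of the cells}
Say that a set is \emph{close} to $Z\subset V$ if each of its points lies within $C_0\epsilon\delta(y)$ of some $y\in Z$.

\begin{lem}\label{skeleton}
The graph of $\sQ$ has an embedding into the $1$-skeleton of $\sT$, taking each edge $E$ to an arc $\gamma^0_E$, with the following properties.
\begin{enumerate}
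\item The set $h(\gamma^0_E)$ is close to $E$. If $E$ is an edge of a regular cell, then $\gamma_E^0=E$, with the end points fixed.
\item The arcs corresponding to $\partial Q$ bound a Jordan polygon $U_Q^0\subset X$, with the same orientation. These polygons tile $X$.
\item The symmetric difference of $h(U_Q^0)$ and $Q$ is close to $\partial Q$.
\end{enumerate}
\end{lem}

\begin{proof}
For a continuum $Z\subset V$, let $\St(Z)$ be the union of the sides of all triangles that meet $h^{-1}(Z)$. It is a finite connected graph whose image is close to $Z$. For an edge $E$, let $P_E=E$ if $E$ meets a regular cell, and $P_E=\St(E)$ otherwise. For a vertex $y$ of $\sQ$, let $K_y=\{y\}$ if $y$ lies in a regular cell, and $K_y=\St(100\epsilon\overline{D_y})$ otherwise. Graphs belonging to disjoint edges or vertices of $\sQ$ are disjoint, and $P_E$ meets $K_y$ when $y\in E$.

For $E=[y,y']$ choose a shortest edge path in $P_E$ from $K_y$ to $K_{y'}$. If $y$ lies in a regular cell, the three paths at $y$ are straight and meet only at $y$. Otherwise they are disjoint. Indeed, a common vertex of two of them would have its image in $5\epsilon D_y$. All edges of $\sT$ at that vertex would then belong to $K_y$, contrary to minimality.

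In the second case, join the three end points by a minimal connected subgraph of $K_y$. It is a tripod, or a path having one of the three points in its interior. Either way, it extends the three paths to arcs that meet only at a common end point. This defines the arcs $\gamma_E^0$ and proves (1).

The image under $h$ of the cycle corresponding to $\partial Q$ is a Jordan curve. It is homotopic to $\partial Q$, edge by edge, within a set close to $\partial Q$. This gives (3) and the orientation, so its winding numbers are $0$ or $1$. Let $y\in V$ lie on none of these curves, and add their winding numbers about $y$. Only cells meeting $D_y$ contribute. Arcs common to two such cells cancel, and the homotopies of the remaining arcs avoid $y$. So the sum is the same as for the original cells, namely $1$. This proves (2).
\end{proof}

\section{Step 3: Refined partition $\{U_Q\}$}

A cell that is not regular is called \emph{transitional} if it meets a regular cell, and \emph{active} otherwise. For an active cell, the number of triangles in $U_Q^0$ is not bounded. We reshape these polygons by pushing tree-like fingers into them.

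\begin{prop}\label{refine}
There are arcs $\gamma_E$ and Jordan polygons $U_Q$ tiling $X$, with the same incidences and orientations as in $\sQ$. There is also a fat triangulation $\sT'$, containing the arcs in its $1$-skeleton, that divides each $T\in\sT$ into triangles of diameter comparable to $\diam T$. They have the following properties.
\begin{enumerate}
\item We have $|U_Q|\sim|Q|$, and $h(U_Q)\subset\frac12D_y$ for all $y\in Q$.
\item If $Q$ is regular, then $U_Q=Q$ and $\gamma_E=E$ for its edges.
\item If $Q$ is transitional, then $U_Q$ consists of boundedly many triangles.
\item If $Q$ is active, then no vertex of $\sT'$ lies in the interior of $U_Q$. Moreover, for each edge $E$ of $Q$,
\begin{equation}\label{heavy}
\sum_{e\subset\gamma_E}|e|^2\sim|Q|,
\end{equation}
where $e$ runs over the edges of $\sT'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q$ be active and let $E$ be one of its edges. Let $D$ be a disk of radius $\delta/C_0$ about the point one third of the way along $E$, in the positive direction of $\partial Q$. We take $C_0$ so large that the disks $2D$ for different pairs $(Q,E)$ are disjoint and meet no other edges. Let $D'\subset D\cap Q$ be an open disk whose radius and distance from $E$ are a quarter of the radius of $D$.

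By Lemma \ref{skeleton}, $h^{-1}(D')\subset U_Q^0$, whereas $h^{-1}(D)\not\subset U_Q^0$. Follow a path in $h^{-1}(D)$ that avoids the vertices, from $h^{-1}(D')$ until it first meets $\partial U_Q^0$. It ends on an edge of $\sT$ in $\gamma_E^0$, which we call a \emph{gate}. The triangles of $U_Q^0$ that meet the path or $h^{-1}(D')$ form a connected family in the adjacency graph, of total area $\gs|Q|$. Different pairs $(Q,E)$ have disjoint families and distinct gates. Extend spanning trees of these families to a spanning forest of the adjacency graph of $U_Q^0$, with one tree for each $E$.

For a triangle $T\subset U_Q^0$, take the hexagon spanned by the trisection points of its sides, and shrink it by the factor $\frac12$ towards the barycenter. Three sides of the small hexagon face sides of $T$. The convex hull of such a side and the middle third of the side it faces is an \emph{arm}. The other three sides face vertices of $T$. The convex hull of such a side and the vertex it faces is a \emph{spike}.

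Select the arms that lead to the gates of $Q$ or to sides crossed by the forest. For each interior vertex of $U_Q^0$, select exactly one spike ending there. Let $F_T$ be the small hexagon together with the selected arms and spikes in $T$. The union of the sets $F_T$ over one tree is a \emph{finger}. It is a Jordan polygon, since it consists of disks glued along segments in the pattern of a tree. The fingers are disjoint, and each meets the embedded graph only in the middle third of its gate.

Remove each finger from $U_Q^0$ and attach it to the polygon on the other side of its gate. That is, replace the middle third of the gate by the rest of the boundary of the finger. Doing so for all active cells defines $\gamma_E$ and $U_Q$. Property (2) is clear. A fixed portion of each triangle lies outside the fingers, and $U_Q$ is contained in the union of $U_Q^0$ and its neighbors. So Lemma \ref{skeleton} gives (1).

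Cut each triangle $T$ as above into $F_T$ and the closures of the components of $T\setminus F_T$, and leave the other triangles whole. The pieces are Jordan polygons. Count the trisection points of a gate as vertices on both of its sides. There are finitely many shapes of pieces. For each shape fix a triangulation by diagonals, and call the result $\sT'$. Now (3) follows from (1) and Lemma \ref{scale}.

Let $Q$ be active. A vertex of $\sT'$ in $U_Q^0$ is a vertex of a finger, or a vertex of $\sT$ on $\partial U_Q^0$. In both cases it lies on one of the new arcs. The same is true for the vertices of the fingers attached to $U_Q$. Hence $U_Q$ has no interior vertices. Finally, in each triangle $T$ of the tree belonging to $(Q,E)$, the arc $\gamma_E$ contains an edge $e$ with $|e|^2\sim|T|$. This gives the lower bound in \eqref{heavy}, and the upper bound follows from (1).
\end{proof}

\section{Step 4: Filling a cell with thin strips}

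The next lemma is our counterpart of the strip decomposition in \cite{KPZ}. Its constant does not depend on the number of triangles.

\begin{lem}\label{fill}
Let $U$ be a Jordan polygon triangulated by diagonals into at least two $K$-fat triangles, and let $Q\in\sQ$. Let $\varphi\colon\partial U\to\partial Q$ be a sense-preserving homeomorphism, affine on each boundary edge $e$. Suppose that the numbers $\lambda_e=|\varphi(e)|/|\partial Q|$ satisfy
\[
K^{-1}|e|^2\le\lambda_e|U|\le K|e|^2 .
\]
Then $\varphi$ extends to a PL homeomorphism $g\colon U\to Q$ with constant Jacobian, and
\[
|Dg|\le C(K)\frac{\diam Q}{\diam T}\qquad\text{on each triangle }T .
\]
\end{lem}

\begin{proof}
In this proof constants depend only on $K$.

\smallskip
\emph{The masses.} Join the barycenter $c_T$ of each triangle to its vertices by three \emph{spokes}. The spokes cut $U$ into a triangle $Z_e$ for each boundary edge $e$ and a quadrilateral $Z_\sigma$ for each diagonal $\sigma$. Let $\mu=\kappa|\cdot|/|U|$, where the constant $\kappa$ is so large that $\lambda_e\le\mu(T)/2$ whenever $e\subset T$.

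Give each boundary edge $e$ of $T$ the mass $a_e=\lambda_e/2$, and divide the rest of $\mu(T)$ equally among the diagonals of $T$. Let $a_\sigma$ be the total received by $\sigma$. Each side of $T$ now has mass comparable to $\mu(T)$. By Lemma \ref{transfer}, a PL homeomorphism fixing $\partial U$ takes $\mu$ to the measure that is uniform on each $Z_e$ and $Z_\sigma$, with masses $a_e$ and $a_\sigma$. It has bounded derivative and moves points only between triangles of comparable size. So it suffices to find a map that takes this new measure to a multiple of area.

\smallskip
\emph{The widths.} The adjacency graph is a tree. As its root choose an \emph{ear}, that is, a triangle with two boundary edges, and let $\sigma_0$ be its diagonal. Write $\sigma'\prec\sigma$ if $\sigma$ lies between $\sigma'$ and the root. Each diagonal has at most two immediate successors away from the root. For $0\le b_\sigma\le a_\sigma$ put
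\[
L_\sigma=2\sum_{\sigma'\preceq\sigma}b_{\sigma'},\qquad H_\sigma=1+\kappa-\sum_{\sigma'\succ\sigma}b_{\sigma'} .
\]
Then $2b_\sigma\le L_\sigma\le2\kappa$ and $1+b_\sigma\le H_\sigma\le1+\kappa$. By Brouwer's fixed point theorem on $\prod_\sigma[0,a_\sigma]$, we can choose the widths so that
\begin{equation}\label{widths}
b_\sigma=\frac{a_\sigma}{1+2H_\sigma+L_\sigma-2b_\sigma}\qquad\text{for all }\sigma .
\end{equation}
In particular $b_\sigma\sim a_\sigma$ and $L_{\sigma_0}\sim1$.

\smallskip
\emph{The model.} Walk once around $U$ just inside its boundary, starting at the tip of the root. We pass along each boundary edge once and cross each diagonal twice. Between consecutive events we are in a corner of a triangle.

Start with the segment from $(-\frac12,-1)$ to $(-\frac12L_{\sigma_0},0)$. When we pass along $e$, move its lower end to the right by $\lambda_e$. When we cross $\sigma$, move its upper end to the right by $b_\sigma$. We obtain one segment, a \emph{rung}, for each corner. The first and the last rung both belong to the tip of the root. The rungs cut the trapezoid with vertices $(\pm\frac12,-1)$ and $(\pm\frac12L_{\sigma_0},0)$ into triangles. There is one triangle $Y_e$ of area $a_e$ for each $e$, and there are two of area $b_\sigma/2$ for each $\sigma$.

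The bases of the latter two are the end segments of an interval of length $L_\sigma$. Let $O_\sigma$ be the rectangle of height $H_\sigma$ above this interval. The \emph{arch} of $\sigma$ is the part of $O_\sigma$ within distance $b_\sigma$ of its left, upper or right side. The rest of $O_\sigma$ is filled exactly by the rectangles of the successors of $\sigma$, standing side by side. Let $Y_\sigma$ be the arch together with its two triangles. By \eqref{widths}, $|Y_\sigma|=a_\sigma$.

The sets $Y_e$ and $Y_\sigma$ tile the union of the trapezoid and $O_{\sigma_0}$. On the boundary of this union, except on the open bottom side, identify $(x_1,x_2)$ with $(-x_1,x_2)$. The result is a fat polygon $\Pi$ of diameter comparable to $1$. Its boundary is the bottom side, closed up to a loop of length $1$.

\smallskip
\emph{The spokes.} Map each $e$ affinely onto the base of $Y_e$. If $T$ has three diagonals, two of them are the successors of the third, and we send $c_T$ to the top of the common side of their rectangles. Otherwise we send $c_T$ to the apex of $Y_e$, where $e$ is a boundary edge of $T$. For an ear, the two choices of $e$ give the same point of $\Pi$.

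If the rung of a corner of $T$ starts at the image of $c_T$, map the spoke to that corner affinely onto the rung. If not, the image of $c_T$ is joined to the rung by a path along the lateral and upper sides of $O_\sigma$, where $\sigma$ is a diagonal of $T$ at that corner which leads away from the root. This path has length comparable to $1$. Map the first half of the spoke onto it with constant speed, and the second half affinely onto the rung.

The sets $Y_e$ and $Y_\sigma$ are closed disks in $\Pi$. If $\sigma$ has no successor, the two inner sides of its arch coincide and lie inside $Y_\sigma$. If $\sigma=\sigma_0$, the outer side of the arch is glued to itself and lies inside $Y_\sigma$. All other sides of arches, and all rungs, lie on the images of the spokes. Thus we have embedded the graph of spokes and boundary edges in $\Pi$, so that $\partial Z_e$ and $\partial Z_\sigma$ go onto $\partial Y_e$ and $\partial Y_\sigma$.

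\smallskip
\emph{The strips.} Map $Z_e$ affinely onto $Y_e$. The derivative is $\ls1/\diam Z_e$, because $Z_e$ is fat and $Y_e$ is bounded.

To treat $Z_\sigma$ we straighten $Y_\sigma$, omitting the index $\sigma$ from $b,H,L$. The arch is foliated by the three-sided paths at distance $b\tau$ from its outer side, $0\le\tau\le1$. Let $\xi$ be the signed arc length on such a path, measured from its midpoint. In these coordinates the arch is the trapezoid
\[
0\le\tau\le1,\qquad|\xi|\le H+L/2-2b\tau .
\]
To its two slanted sides attach the triangles with apexes $(\pm(H+L/2-b+1),\frac12)$, and map them affinely onto the two triangles of $Y_\sigma$. We obtain a fat convex hexagon of diameter comparable to $1$, together with a PL map onto $Y_\sigma$. This map has bounded derivative and multiplies area by $b$.

If $\sigma$ has no successor, glue the side $\tau=1$ to itself by $\xi\mapsto-\xi$. If $\sigma=\sigma_0$, do the same with the side $\tau=0$. The result is a fat polygon $\hat Y_\sigma$, and the map $\hat Y_\sigma\to Y_\sigma$ is a homeomorphism. The induced map $\partial Z_\sigma\to\partial\hat Y_\sigma$ takes each half-spoke affinely onto a segment of length comparable to $1$. By Lemma \ref{fat} it has an extension with constant Jacobian and derivative $\ls1/\diam Z_\sigma$. Together these maps form a homeomorphism $U\to\Pi$ that takes our measure to area.

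\smallskip
\emph{The cell.} Scale $Q$ to have perimeter $1$. Then $\varphi$ induces a length-preserving map $\partial\Pi\to\partial Q$. Factor it through the boundary of a square of perimeter $1$. Choose the positions of the four corners at distance $\gs1$ from the corners of $Q$ and from the glued point of $\partial\Pi$. Lemma \ref{fat} applies to both factors. It gives a homeomorphism $\Pi\to Q$ with constant Jacobian and bounded derivative, and this completes the construction.
\end{proof}

\begin{cor}\label{g}
There is a PL homeomorphism $g\colon X\to V$ which is the identity on the regular cells and satisfies
\[
|g-h|\le\tfrac12\,\delta\circ g,\qquad|Dg|\ls1+M .
\]
Its Jacobian is constant on each $g^{-1}(Q)$ and comparable to $1$.
\end{cor}

\begin{proof}
Let $g=\id$ on the regular cells. Map each remaining arc $\gamma_E$ onto $E$, affinely on each edge $e$ of $\sT'$, with $|g(e)|$ proportional to $|e|^2$. Extend to $U_Q$ by Lemma \ref{fat} if $Q$ is transitional. If $Q$ is active, use Lemma \ref{fill}, whose hypothesis follows from \eqref{heavy}. The estimates follow from Proposition \ref{refine} and Lemma \ref{scale}.
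\end{proof}

\section{Proof of Theorem \ref{cut}}\label{sec:cut}

Let $v_0=\Psi\circ g$ on $X$ and $v_0=u$ elsewhere. Since $\delta\circ h\to0$ at $\partial X$, this map is continuous. It equals $\Psi$ on the regular cells. By \eqref{badarea}, the rest of $X$ has area $\ls\int_RG^q$. Hence \eqref{beta}, \eqref{poinc}, Corollary \ref{g} and the maximal theorem give
\begin{equation}\label{v0}
\int_X|Dv_0-I|^q\ls\int_RG^q .
\end{equation}

The map $v_0$ pushes area on $X$ forward to a density $\rho\sim1$ on $\Psi(V)$. This density is constant on each of the fat triangles $\Psi(S)$, $S\in\sS$. Since $u$ preserves area, $|\Psi(S)|=|h^{-1}(S)|$. So the excess mass in $\Psi(S)$ is
\begin{equation}\label{excess}
\Delta_S=\int_{\Psi(S)}(\rho-1)=\sum_{S'\ne S}\big(\pi(S,S')-\pi(S',S)\big),
\end{equation}
where $\pi(S,S')=|g^{-1}(S)\cap h^{-1}(S')|$. We shall write $\Delta$ as the divergence of a small flux that vanishes near the middle circle. Call $S$ \emph{central} if it meets $N(1/20)$. There are $\sim1/d$ central triangles, each of area $\sim d^2$.

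\subsection{Estimates for the displaced mass}

\begin{lem}\label{leak}
We have $\sum_{S'\ne S}\pi(S,S')\ls\beta_S|S|$. If $S$ is central, the sum is $\ls d\beta_S|S|$.
\end{lem}

\begin{proof}
The sum is always $\ls|S|$, so we may assume that $S$ lies in a regular cell. The sum then equals $|S\setminus h^{-1}(S)|$. Put $f=w-\psi_S$ and $l=\diam S$. Each point $x\in S\setminus h^{-1}(S)$ satisfies $\dist(x,\partial S)\le2|f(x)|$.

Fix $0<\tau\le1$. Consider an inner normal segment $[0,l]$ to a side of $S$; it lies in $D_S$. On almost every such segment, the set of $\xi$ with $\xi\le2|f(\xi)|$ has length at most
\[
2\sup_{[0,\tau l]}|f|+\frac2{\tau l}\int_0^l|f|\le2\int_0^{\tau l}|f'|+\frac4{\tau l}\int_0^l|f| .
\]
Integrating along the three sides and using the Cauchy--Schwarz inequality, we get
\[
\frac{|S\setminus h^{-1}(S)|}{|S|}\ls\tau^{1/2}\Big(\fint_{D_S}|Df|^2\Big)^{1/2}+\frac1{\tau l}\fint_{D_S}|f| .
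\]
Taking $\tau=1$ and using \eqref{poinc} proves the first claim. For central $S$ we have $f=w$ and $l\sim d$, and $\tau=d^2$ gives the bound $d\omega_S$. The left side is also $\ls d$, because $|w|\le\eta d^2$.
\end{proof}

\subsection{Correction of the Jacobian}
If $\pi(S,S')>0$, then $S'$ meets $D_y$ for some $y\in S$. So $S$ and $S'$ are joined by a chain of boundedly many triangles that meet $D_y$. This chain stays within distance $d/300$ of $S$. For each noncentral $S$, send the mass $\pi(S,S')$ along the chain. The resulting flux $\phi_1$ vanishes on all triangles meeting $N(1/30)$. By Lemma \ref{leak}, $|\phi_1(S,\cdot)|/|S|$ is at most a constant times the largest $\beta_{S''}$ among boundedly many triangles $S''$ near $S$.

Let $\Delta'=\Delta-\dv\phi_1$. It consists of the terms of \eqref{excess} that originate in central triangles. So it has total sum zero and is supported on triangles in the interior of $N(1/10)$. By Lemma \ref{leak},
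\[
\sum_S|\Delta'_S|\ls d^2\bar\beta,
\]
where $\bar\beta\le1$ is the average of $\beta_S$ over the central triangles. Moreover $\Delta'=0$ on the triangles meeting $N(1/30)$, because $v_0=\id$ and $\phi_1=0$ there.

The map $v_0$ is injective on $\overline{B_m}$ and equals the identity near $\partial B_m$. Hence it maps $B_m$ onto itself, as does $\Psi$. It preserves area on $B_m\setminus X$. Therefore the sum of $\Delta_S$ over the triangles in $B_m$ is zero. The same holds for $\dv\phi_1$, since $\phi_1$ is summable and vanishes near $\partial B_m$. Thus $\Delta'$ has sum zero on each side of the middle circle.

For each sign, the triangles meeting the ring $\{d/30<\pm(|y|-m)<d/10\}$ form a connected family. Using spanning trees of these two families, we write $\Delta'=\dv\phi_2$ with $|\phi_2|\ls d^2\bar\beta$.

The flux $\phi=\phi_1+\phi_2$ satisfies $\dv\phi=\Delta$ and $|\phi(S,\cdot)|\ls|S|$. It vanishes on the triangles meeting $N(1/40)$. By Jensen's inequality and \eqref{beta},
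\[
\sum_S\Big(\frac{\max|\phi(S,\cdot)|}{|S|}\Big)^q|S|\ls\sum_S\beta_S^q|S|+d\bar\beta^q\ls\int_RG^q .
\]
Apply Lemma \ref{transfer} to the triangulation $\Psi(\sS)$ with $\rho'=1$. We obtain a homeomorphism $\theta$ of $\Psi(V)$ which is the identity on $N(1/40)$ and satisfies
\begin{equation}\label{theta}
|D\theta|\ls1,\qquad\int_{\Psi(V)}|D\theta-I|^q\ls\int_RG^q .
\end{equation}

Define $v=\theta\circ v_0$ on $X$ and $v=u$ elsewhere. Then $v\colon X\to u(X)$ is a PL homeomorphism with Jacobian $1$, equal to the identity on $N(1/40)$. Since
\[
|Dv-I|\ls|Dv_0-I|+|D\theta-I|\circ v_0
\]
and $\rho\sim1$, estimates \eqref{v0} and \eqref{theta} give $\int_X|Dv-I|^q\ls\int_RG^q$. Finally $|v-u|\ls\delta\circ h$. So $v-u\in W^{1,p}(X)$ tends to zero at $\partial X$, and its extension by zero belongs to $W^{1,p}(B_t)$, with zero derivative almost everywhere outside $X$. Hence $v\in\cA^p(B_t)$ and \eqref{cutest} holds. \qed

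\section{Proofs of Theorem \ref{main} and Corollary \ref{lsc}}

Cutting the map $v$ of Theorem \ref{cut} along the middle circle gives two maps in $\cA^p(B_t)$:
\[
v^{\rm in}=\begin{cases}\id&\text{in }B_m,\\ v&\text{outside }B_m,\end{cases}
\qquad
v^{\rm out}=\begin{cases}v&\text{in }B_m,\\ \id&\text{outside }B_m.\end{cases}
\]
They take the place of the two comparison maps in \cite{E}. The rest of the argument adapts the blow-up method of \cite{E,EG1}.

Let $W$ be as in Theorem \ref{main}. For $A\in\SL$ with $|A|\le N$, put
\[
W_A(F)=W(AF)-W(A)-DW(A):A(F-I).
\]
From now on constants may depend on $W$ and $N$. We have
\begin{equation}\label{growth}
|W_A(F)|\ls\Lambda(F-I),\qquad|DW_A(F)|\ls|F-I|+|F-I|^{p-1}.
\end{equation}
The integral of an affine function of the gradient depends only on the boundary values. So if $u$ is a local minimizer for $W$, then $A^{-1}u$ is one for $W_A$. For the same reason, \eqref{qc} gives
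\begin{equation}\label{qcA}
\int W_A(Dv)\gs\int\Lambda(Dv-I)
\end{equation}
whenever $v\in\cA^p(B_1)$ and $v-\id$ has compact support.

\begin{lem}\label{cacc}
There is $\vartheta<1$, depending only on $W$ and $N$, with the following property. Let $u\in\cA^p(B_1)$ be a local minimizer for $W_A$. Suppose that $\frac12\le s<t<1$ and $|u-\id|\le\eta(t-s)^2$ in $B_t$. Then
\[
\int_{B_s}\Lambda(Du-I)\le\vartheta\int_{B_t}\Lambda(Du-I)+\int_{B_t}\Lambda\Big(\frac{u-\id}{(t-s)^4}\Big).
\]
\end{lem}

\begin{proof}
Let $\mathcal E=\int_R\big(\Lambda(Du-I)+\Lambda(d^{-4}(u-\id))\big)$. By \eqref{cutest} and \eqref{growth}, the integrals over $R$ of $|W_A(Du)|$, $|W_A(Dv^{\rm in})|$ and $|W_A(Dv^{\rm out})|$ are $\ls\mathcal E$. Using \eqref{qcA} and then minimality, we get
\begin{align*}
\int_{B_s}\Lambda(Du-I)&\ls\int_{B_t}W_A(Dv^{\rm out})\le\int_{B_t}W_A(Du)+C\mathcal E\\
&\le\int_{B_t}W_A(Dv^{\rm in})+C\mathcal E\ls\mathcal E .
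\end{align*}
Thus $\int_{B_s}\Lambda(Du-I)\le C\mathcal E$. Add $C\int_{B_s}\Lambda(Du-I)$ to both sides and divide by $C+1$.
\end{proof}

\begin{lem}\label{decay}
For each $N$ there is $C_N$ such that for each $0<\tau<\frac14$ there is $\lambda_0>0$ with the following property. Let $u$ be a local minimizer in $B(x,r)$. Suppose that $A\in\SL$, $|A|\le N$, $0<\lambda\le\lambda_0$ and
\[
\fint_{B(x,r)}\Lambda(Du-A)\le\lambda^2 .
\]
Then there is $A'\in\SL$ with $|A'-A|\le C_N\lambda$ and
\[
\fint_{B(x,\tau r)}\Lambda(Du-A')\le C_N\tau^2\lambda^2 .
\]
\end{lem}

\begin{proof}
Suppose that the claim fails for some $\tau$, along a sequence with $\lambda_k\to0$ and $A_k\to A$. The constants below do not depend on $\tau$, and we get a contradiction once $C_N$ exceeds them. Rescale to $B_1$, multiply by $A_k^{-1}$ and add a constant. This gives local minimizers $u_k=\id+\lambda_kz_k$ for $W_{A_k}$ with
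\[
\int_{B_1}z_k=0,\qquad\int_{B_1}\Lambda(Du_k-I)\ls\lambda_k^2 .
\]
Along a subsequence, $z_k\to z$ weakly in $W^{1,2}$ and strongly in $L^2$. The constraint reads $\dv z_k=-\lambda_k\det Dz_k$, so $\dv z=0$.

Let $\xi\in C_c^\infty(B_1,\R^2)$ be divergence free, with flow $\Phi_\varsigma$. The maps $u_k\circ\Phi_\varsigma$ are admissible. Changing variables and differentiating at $\varsigma=0$ gives
\[
\int DW_{A_k}(Du_k):(Du_k\,D\xi)=0 .
\]
Let $\mathbb B=D^2W_A(I)$. By \eqref{growth} and the continuity of $D^2W$, for every $\kappa>0$ and all large $k$ we have
\[
|DW_{A_k}(F)-\mathbb B(F-I)|\le\kappa|F-I|+C_\kappa\Lambda(F-I).
\]
Also $|DW_{A_k}(F)||F-I|\ls\Lambda(F-I)$. Dividing by $\lambda_k$ and passing to the limit, we find that $\int\mathbb B(Dz,D\xi)=0$. On the other hand, \eqref{qcA} applied to $\Phi_\varsigma$ with $\varsigma\to0$ yields
\begin{equation}\label{coerc}
\int\mathbb B(D\xi,D\xi)\gs\int|D\xi|^2 .
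\end{equation}
Hence the stream function of $z$ solves a homogeneous elliptic equation of fourth order with constant coefficients. So $z$ is smooth, and $|Dz|+|D^2z|\ls1$ on $B_{1/2}$.

Since $Dz(0)$ has trace zero, the affine maps
\[
\ell_k(x)=\lambda_kz(0)+\exp(\lambda_kDz(0))x
\]
preserve area. Put $A_k'=A_kD\ell_k$, so that $|A'_k-A_k|\ls\lambda_k$. The maps
\[
\tilde u_k(x)=\ell_k^{-1}(u_k(2\tau x))/(2\tau)
\]
are local minimizers for $W_{A_k'}$. By \eqref{osc} they converge to the identity uniformly on $B_1$. Moreover $(\tilde u_k-\id)/\lambda_k$ converges in $L^2(B_1)$ to
\[
\big(z(2\tau x)-z(0)-2\tau Dz(0)x\big)/(2\tau),
\]
which has modulus $\ls\tau$. If $p>2$, then $\lambda_k^{-2/p}(\tilde u_k-\id)$ is bounded in $W^{1,p}$ and tends to zero in $L^2$, hence also in $L^p$. By Lemma \ref{cacc}, the bounded function
\[
\Theta(t)=\limsup_{k\to\infty}\lambda_k^{-2}\int_{B_t}\Lambda(D\tilde u_k-I)
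\]
satisfies
\[
\Theta(s)\le\vartheta\Theta(t)+C\tau^2(t-s)^{-8}\qquad\text{for }\tfrac12\le s<t<1 .
\]
Iterating along radii with geometrically decreasing gaps, as in \cite[Lemma 6.1]{G}, we obtain $\Theta(\frac12)\ls\tau^2$. So $A_k'$ has the required properties for large $k$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega_0$ be the set of points $x_0$ for which some $A\in\SL$ satisfies $\fint_{B(x_0,r)}\Lambda(Du-A)\to0$ as $r\to0$. It has full measure by Lebesgue's theorem. Fix such a point and $0<\alpha<1$. Take $N=|A|+1$ and $\tau$ with $C_N\tau^2\le\tau^{2\alpha}$. Then take $\lambda\le\lambda_0$ with $C_N\lambda\le1-\tau^\alpha$.

For some $r>0$, the hypothesis of Lemma \ref{decay} holds at all $x$ near $x_0$. The lemma can then be iterated, and it gives matrices $A_j$ with $|A_j|\le N$ and
\[
\fint_{B(x,\tau^jr)}|Du-A_j|^2\le\tau^{2\alpha j}\lambda^2\qquad\text{for all }j .
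\]
By Campanato's criterion, $Du\in C^{0,\alpha}$ near $x_0$. In particular $\Omega_0$ is open.

The last assertion is a standard bootstrap. Near $x_0$ the map $u$ is a diffeomorphism. Let $\Sigma=(DW(Du)Du^T)\circ u^{-1}$. The variations $\Phi_\varsigma\circ u$ show that $\dv\Sigma$ annihilates divergence-free fields, so it is a gradient $\nabla P_0$. Since $\dv\nabla P_0=\dv\dv\Sigma$, we have $P_0\in C^{0,\alpha}$. Then $P=P_0\circ u$ satisfies \eqref{EL}.

Difference quotients of $(u,P)$ solve a linear system in divergence form with $C^{0,\alpha}$ coefficients, obtained from \eqref{EL} and $\det Du=1$. Because $\dv\cof Dz=0$, its operator frozen at $x_0$ is
\[
(z,\varpi)\mapsto\big(\dv(D^2W(A)Dz-\varpi\cof A),\ \cof A:Dz\big).
\]
By \eqref{coerc}, this is an elliptic operator of Stokes type in the sense of Douglis and Nirenberg. The interior Schauder estimates \cite[Chapter 6]{M} give $u\in C^{2,\alpha}$ and $P\in C^{1,\alpha}$, and repeating the argument gives smoothness.
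\end{proof}

\begin{proof}[Proof of Corollary \ref{lsc}]
We use the blow-up method of Fonseca and M\"uller \cite{FM}. Let $u_k\in\cA^p(\Omega)$ converge weakly to $u$. Jacobians converge as distributions, so $u\in\cA^p(\Omega)$. Pass to a subsequence along which the energies tend to their lower limit, and along which $W(Du_k)\,dx$ and $|Du_k|^p\,dx$ converge weakly to measures $\mu$ and $\nu$. It suffices to show that $\frac{d\mu}{dx}\ge W(Du)$ almost everywhere.

At almost every $x_0$, both measures have finite densities, and $u$ is differentiable in the $L^p$ sense with $A=Du(x_0)\in\SL$. Rescaling, multiplication by $A^{-1}$ and a diagonal argument give a bounded sequence $\tilde u_j\in\cA^p(B_1)$ with
\[
\tilde u_j\to\id\ \text{ in }L^p,\qquad\fint_{B_1}W(AD\tilde u_j)\to\frac{d\mu}{dx}(x_0).
\]
By \eqref{osc} the convergence is locally uniform. Given $\kappa>0$, pass to a subsequence and choose $1-\kappa<s<t<1$ so that $\int_R(1+|D\tilde u_j|^p)\le\kappa$. Theorem \ref{cut} applies for large $j$. Quasiconvexity and \eqref{cutest} give
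\[
|B_t|W(A)\le\int_{B_t}W(ADv_j^{\rm out})\le\int_{B_1}W(AD\tilde u_j)+C\kappa+o(1).
\]
Letting $j\to\infty$ and then $\kappa\to0$ proves lower semicontinuity. The existence of minimizers follows by the direct method.
\end{proof}

\end{document}
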